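\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\Q{\mathbf Q}
\def\tP{\widetilde{\mathbf P}}
\def\tE{\widetilde{\mathbf E}}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\ff{\mathfrak f}
\def\fs{\mathfrak s}
\def\one{\mathbf 1}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textit{Step #1.}}\ }

\title{Sine-Liouville Gravity in the Entire Collapse Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

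\begin{abstract}
We construct the sine-Gordon model coupled to two-dimensional gravity on
every closed surface and for every momentum $1\le\beta<2$, provided the
cosmological constant is large on the scale set by the coupling. Finitely
many local counterterms suffice, and the limit obeys the Weyl anomaly formula
with total central charge $26$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed connected oriented Riemannian surface, with
Laplacian $\Delta\ge0$, area measure $v_g$, Gauss curvature $K_g$ and Euler
characteristic $\chi$. The sine-Gordon model coupled to gravity, or
\emph{sine-Liouville gravity}, is the formal measure
\begin{equation}\label{eq-formal}
 \exp\Big(\int_\Sigma\Big[-\frac{|d\varphi|^2+|dY|^2+4K_g\varphi}{4\pi}
 +\lambda e^{\alpha\varphi}\cos\beta Y-\mu e^{2\varphi}\Big]dv_g\Big)
 D\varphi\,DY,\qquad \alpha:=2-\beta .
\end{equation}
Here $\lambda\in\R$ is the coupling and $\mu>0$ is the cosmological constant.
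The cosine is a relevant perturbation for $\beta<2$. Two opposite charges at
distance $r$ carry the weight $r^{-\alpha^2-\beta^2}$, and the expansion in
$\lambda$ produces neutral clusters $e^{n\alpha\varphi}$ with $n$ even. Those
with $n\alpha\le2$ are at least as relevant as the cosmological term. They
exist when $\beta\ge1$, and a new one appears at each threshold
$\beta=2-1/j$. We call $1\le\beta<2$ the \emph{collapse regime}.

To regularize \eqref{eq-formal}, fix a nonincreasing
$\varrho:[0,\infty)\to[0,1]$ with $\varrho(0)=1$, such that
$r\mapsto\varrho(r^2)$ is a Schwartz function with Fourier transform supported
in $[-1,1]$.\footnote{For instance
$\varrho(r^2)=C\int_r^\infty s\,\phi(s)^2ds$, where $\phi$ is real and even
and $0\ne\hat\phi\in C_c^\infty(-\frac12,\frac12)$.}
Let $(\Lambda_j,e_j)_{j\ge1}$ be the nonzero eigenvalues and the corresponding
orthonormal eigenfunctions of $\Delta$. Let $X_T,X'_T$ be independent centered
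Gaussian fields with covariance
\begin{equation}\label{eq-cov}
 C^0_T=2\pi\sum_{j\ge1}\varrho(e^{-2T}\Lambda_j)\,\Lambda_j^{-1}\,e_j\otimes e_j .
\end{equation}
On $H^{-2}(\Sigma)\times\big(H^{-2}(\Sigma)/\frac{2\pi}\beta\mathbb Z\big)$,
define the free measure $P_{g,T}$ by
\[
 \int F\,dP_{g,T}=\int_\R dc\int_0^{2\pi/\beta}dy\
 \E\Big[F(c+X_T,y+X'_T)\,e^{-\frac1\pi\int K_g(c+X_T)dv_g}\Big].
\]
Put $N:=\lfloor2/\alpha\rfloor$ and $h_-:=\max(-h,0)$. Given real constants
$\gamma_n$ and $\gamma_*$, set
\begin{equation}\label{eq-bare}
 \mathcal U_\lambda(h,y)=\lambda e^{\alpha h}\cos\beta y
 +\sum_{\substack{2\le n\le N\\ n\text{ even}}}\gamma_n\lambda^ne^{n\alpha h}
 -\gamma_*\lambda^Nh_-^2e^{2h}-(1+h_-)e^{2h}.
\end{equation}
The regularized model is
\begin{equation}\label{eq-nuT}
 \nu_{g,T}:=\exp\Big(e^{2T}\int_\Sigma
 \mathcal U_{\lambda\mu^{-\alpha/2}}\big(\varphi-2T+\tfrac12\ln\mu,\,Y\big)\,dv_g\Big)P_{g,T}.
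\end{equation}
The first term of \eqref{eq-bare} gives the usual normalization
$\lambda e^{(\beta^2-\alpha^2)T/2}e^{\alpha\varphi}\cos\beta Y$. The last gives
$\mu e^{2\varphi}$ in the derivative normalization of critical Gaussian
multiplicative chaos \cite{DRSV14}. The other terms are counterterms.

Our first theorem removes the cutoff. We write $\bar\varphi,\bar Y$ for the
$v_g$-averages of the fields, and $\mathsf p$ for the standard Gaussian density
on the cylinder $\R\times(\R/\frac{2\pi}\beta\mathbb Z)$.

\begin{theorem}\label{thm-exist}
Let $\beta\in[1,2)$. There are constants $\gamma_n,\gamma_*$ and
$\lambda_0>0$, depending only on $\beta$ and $\varrho$, with $\gamma_*=0$
unless $2/\alpha$ is an even integer, such that the following holds. For every
$(\Sigma,g)$, every $\mu>0$ and every $|\lambda|\le\lambda_0\mu^{\alpha/2}$,
there is a measure $\nu_g$ such that for all $\vartheta>0$,
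\begin{equation}\label{eq-conv}
 e^{(2\chi+\vartheta)\bar\varphi}\,\nu_{g,T}\longrightarrow
 e^{(2\chi+\vartheta)\bar\varphi}\,\nu_g\qquad\text{as }T\to\infty,
\end{equation}
weakly as finite measures. Moreover, there are $Z_0,Z_1>0$, independent of
$\lambda$ and $\mu$, such that as $c\to-\infty$,
\begin{equation}\label{eq-small}
 \int\mathsf p(\bar\varphi-c,\bar Y-y)\,e^{2\chi\bar\varphi}\,d\nu_g
 =Z_0+Z_1\lambda e^{\alpha c}\cos\beta y+o(e^{\alpha c}).
\end{equation}
\end{theorem}

By \eqref{eq-small}, the measure $\nu_g$ is nonzero and determines $\lambda$,
so the interaction survives in the limit. In genus at least two we may take
$\vartheta=-2\chi$, and the partition function converges to a finite positive
number.

Our second theorem says that the limit is a conformal theory, as a model
coupled to gravity must be.

\begin{theorem}\label{thm-weyl}
In the setting of Theorem~\ref{thm-exist}, for every
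$\omega\in C^\infty(\Sigma)$ and every measurable $F\ge0$,
\[
 \int F(\varphi+2\omega,Y)\,d\nu_{e^{2\omega}g}
 =\exp\Big(\frac1\pi\int_\Sigma\big(|d\omega|^2+2K_g\omega\big)dv_g\Big)
 \int F(\varphi,Y)\,d\nu_g .
\]
\end{theorem}

We have left out the Gaussian normalization $v_g(\Sigma)/\det'\Delta$. By
Polyakov's formula, including it changes the coefficient
$\frac1\pi=\frac{24}{24\pi}$ into $\frac{26}{24\pi}$. The total central charge
is therefore $26$ for every admissible $\lambda$.

\begin{remark}
The hypothesis on $\lambda$ does not make the interaction uniformly weak. The
zero mode $c$ is integrated over $\R$, so the effective coupling
$\lambda e^{\alpha c}$ is unbounded. Still, the hypothesis is probably not
optimal: for $1<\beta<2$, the genus zero solution in \cite{Moo92} has no
singularity at real $\lambda$. We do not prove that prediction. Nor do we
integrate over moduli, include winding sectors of $Y$, or compare different
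choices of $\varrho$.
\end{remark}

\subsection{Motivations and related works}

Moore \cite{Moo92} studied \eqref{eq-formal} as a deformation of the $c=1$
string. He defined it by its formal series in $\lambda$ and took the
coefficients from the matrix model, pointing out that such expansions are hard
to analyze in the continuum theory. See also \cite{HK93}. After T-duality the
model describes vortex condensation. The point $\beta=3/2$, which is one of the
thresholds above, is the basis of the matrix model for the two-dimensional
black hole of Kazakov, Kostov and Kutasov \cite{KKK02}. The model is also the
expected scaling limit of a vertex model on random planar graphs \cite{Kos25}.

For $\lambda=0$, the Liouville path integral was constructed in
\cite{DKRV16,GRV19}, and the second paper includes the critical case needed
here. The closest work on the perturbation is by Lacoin, Rhodes and Vargas
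\cite{LRV15}. They define the tachyon field $e^{\alpha\varphi+i\beta Y}$ as a
complex chaos for $0<\beta<1$. At $\beta=1$ one reaches the triple point of
their phase diagram. For $\beta>1$ one is in their phase III, where the field
diverges and a further rescaling leaves only a white noise. So \eqref{eq-formal}
cannot be defined there by exponentiating a limiting random variable. To our
knowledge the measure \eqref{eq-formal} has not been constructed for any
$\beta\in[1,2)$.

Without gravity, the finite volume sine-Gordon model has been treated for all
$\beta<2$. See \cite{NRS86,DH00} for renormalization group methods, and
Bonnefont, Rajam\"aki and Vargas \cite{BRV26} for a probabilistic construction
and a detailed history. Meyer \cite{Mey26} develops the perturbative flow in
the same range. In that model the counterterms are constants, and the effective
coupling decays deterministically at small scales. Neither is true for
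\eqref{eq-formal}. The counterterms depend on $\varphi$, and the effective
coupling is a random field that can be large at any scale.

\subsection{Proof ideas}

Let $\varphi_t$ be the field at scale $e^{-t}$ and let $h_t=\varphi_t-2t$. In a
cell of diameter $e^{-t}$ the effective coupling is $\lambda e^{\alpha h_t}$.
We solve Polchinski's flow equation \cite{Pol84,BK87} up to order $N$. The
error per cell is then of order $e^{(N+1)\alpha h_t}$, and this is summable
over cells and scales because $(N+1)\alpha>2$. As in \cite{BG21,LRV23}, the
approximate solution defines a Girsanov transform. We switch it off in every
cell where the expansion is not small. The remaining density is at most
$e^{C|\lambda|\cN}$ times a cosmological factor, where $\cN$ is a weighted
count of the cells that are high or rough.

The main estimate is that the cosmological term pays for $\cN$, uniformly in the
zero mode. It is related to the one-sided bounds for derivative martingales in
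\cite{LRV22,CHM25}, which in \cite{CHM25} are also uniform in the starting
height. High cells are counted by an explicit convex function. Rough cells are
harder, since the Dirichlet energy is scale invariant and no loss is allowed.
We use the variational method of \cite{BG20} and count them with the
Hardy--Littlewood maximal inequality.

Theorem~\ref{thm-weyl} follows once the stationary solution of the flow is known
to be invariant under special conformal maps. We show that the obstruction would
have an impossible scaling exponent. This is a version of Polchinski's argument
\cite{Pol88} that scale invariance implies conformal invariance.

\medskip\noindent\textbf{Outline of the paper.}
The uniform bounds are proved in \S\ref{sec-bound}. The fine scales are
controlled in \S\ref{sec-fine}, and the two theorems are proved in
\S\ref{sec-pf1} and \S\ref{sec-pf2}. The appendix contains the proofs of three
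deterministic lemmas.

\subsection{Notation convention}

By translating $c$, we may and do take $\mu=1$. We assume
$|\lambda|\le\lambda_0\le1$.
\begin{itemize}[leftmargin=*]
\item Fix $a$ with $2<a<3\wedge(N+1)\alpha$, and put $\theta=a/\alpha>1$. Since
$\theta-1<N\le2/\alpha$,
\begin{equation}\label{eq-exps}
 (1+h^2)e^{2h}\le C\min\{e^{\alpha h},e^{(\theta-1)\alpha h}\}\qquad(h\le0).
\end{equation}
Fix also $a_1\in(\alpha,2)$ and $p>1$ with $a_1(1-1/p)>\alpha$.
\item Constants in $C$ and $\lesssim$ depend only on $\beta$ and $\varrho$.
Those in $C_g$, $O_g$ and $\lesssim_g$ may depend on the surface, and are
uniform on compact smooth families of metrics. None depends on $T,c,y$ or
$\lambda$.
\item Let $g_t=e^{2t}g$, with area $v_t$ and Laplacian $\Delta_t$. We work at
times $t\ge n_0$, where $n_0=n_0(g)$ is a large integer. Balls of radius $20N$
for $g_t$ are then almost Euclidean. On them, the Sobolev, Poincar\'e, elliptic
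and maximal inequalities hold with constants independent of $g$.
\item $\|F\|_{t,x}$ is the maximum of $|\nabla^jF|_{g_t}$ over $0\le j\le2N+4$
and over the closed $g_t$-ball of radius $5N$ about $x$. Omitting $j=0$ gives
$\|F\|'_{t,x}$. For $t\ge s$ we have $\|F\|'_{t,x}\le e^{s-t}\|F\|'_{s,x}$.
\item $\cL:=\frac12\partial_h^2-2\partial_h+2$. Thus
$\cL(e^{2h}P)=\frac12e^{2h}P''$ for any function $P(h)$.
\end{itemize}

\section{Uniform bound for the partition function}\label{sec-bound}

\subsection{Preliminaries: the scale decomposition and the flow}\label{sec-prelim}

The three lemmas of this subsection are proved in the appendix. For smooth
$\omega$, let $k_t^\omega$ be the kernel with respect to $v_t$ of
$-4\pi\,\partial_\tau|_{\tau=0}\,\varrho(\Delta_t+\tau\omega)$, and put
$k_t=k_t^1$. Let $k(x-x')$ be the kernel of $-4\pi\varrho'(\Delta)$ on $\R^2$.
It is smooth, radial and supported in the unit disc, and $k(0)=1$.

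\begin{lemma}\label{lem-kernel}
The kernel $k_t^\omega$ vanishes at $g_t$-distance larger than $1$. In
$g_t$-normal coordinates at $x$, with $\omega_x$ the first order Taylor
polynomial of $\omega$,
\[
 k_t^\omega(\xi,\xi')=k(\xi-\xi')\,\omega_x\big(\tfrac{\xi+\xi'}2\big)
 +O_{g,\omega}(e^{-2t})
\]
in every $C^j$ norm on bounded sets. The derivative at $s=0$ of the covariance
$C^0_t$ for the metric $e^{2s\omega}g$ is
$k_t^\omega+\phi\otimes1+1\otimes\phi$ for some smooth function $\phi$.
\end{lemma}

We next describe the flow in the plane. A configuration consists of points
$x_1,\dots,x_n\in\R^2$ with charges $q_i=\pm1$. Put
$J_{ij}=\alpha^2-q_iq_j\beta^2$. For an affine function
$\omega(x)=\omega_0+\mathbf e\cdot x$, define
\begin{align*}
 \mathsf K_\omega(x)&=\omega(x)\,x-\tfrac12|x|^2\mathbf e,\\
 \mathsf m_\omega&=-2\alpha\sum_i\omega(x_i)
 +\tfrac12\sum_{i,j}J_{ij}\,k(x_i-x_j)\,\omega\big(\tfrac{x_i+x_j}2\big),\\
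 \cA_\omega&=\mathsf m_\omega-\sum_i\mathsf K_\omega(x_i)\cdot\nabla_i,
 \qquad\cA=2+\cA_1 .
\end{align*}
Let $\mathcal X_n$ be the set of configurations with $\sum x_i=0$ and diameter
at most $n-1$. A \emph{kernel of order $n$} is a real element of
$C^{2n}(\mathcal X_n)^*$ that is invariant under $O(2)$ and under $q\mapsto-q$.
We write $u\cA$ for $F\mapsto u(\cA F)$, and $\delta_q$ for evaluation at the
origin with charges $q$. A vector $q$ is \emph{neutral} if $\sum q_i=0$.

Given kernels $u_1,\dots,u_{n-1}$, set
\[
 \mathcal B_n^\omega(F)=\frac12\sum_{j+j'=n}\int_{\R^2}
 (u_j\otimes u_{j'})\Big(F(x)\sum_{i\le j<i'}J_{ii'}\,k(x_i-x_{i'})\,
 \omega\big(\tfrac{x_i+x_{i'}}2\big)\Big)\,d\zeta .
\]
Here $u_j\otimes u_{j'}$ acts on the variables $\xi_i$, where
$x_i=\xi_i+j'\zeta/n$ for $i\le j$ and $x_i=\xi_i-j\zeta/n$ for $i>j$. Then
$\mathcal B_n:=\mathcal B_n^1$ is a kernel of order $n$, and it is a bounded
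quadratic function of $u_1,\dots,u_{n-1}$.

\begin{lemma}\label{lem-flow}
Let $u_1=\frac12(\delta_++\delta_-)$. There are kernels $u_n(s)$, for $s\ge0$
and $2\le n\le N$, and kernels $r_n$ such that
\begin{equation}\label{eq-flow}
 \partial_su_n=u_n\cA+\mathcal B_n-r_n\qquad(1\le n\le N).
\end{equation}
For $n\ge2$, both $u_n(0)$ and $r_n$ are linear combinations of the $\delta_q$
with $q$ neutral. We have $r_n=0$ unless $n\alpha=2$. As $s\to\infty$, $u_n(s)$
converges in norm to a stationary solution $u_n^*$ of \eqref{eq-flow}.
\end{lemma}

The counterterms in \eqref{eq-bare} are defined by $\gamma_n:=u_n(0)(1)$ and
$\gamma_*:=r_N(1)$. The next lemma is needed only for Theorem~\ref{thm-weyl}.

\begin{lemma}\label{lem-conformal}
Let $\omega$ be affine, let $F$ be smooth and symmetric under permutations, and
build $\mathcal B_n^\omega$ from the $u_j^*$. With
$\overline{\mathsf K}_\omega=\frac1n\sum_i\mathsf K_\omega(x_i)$ and
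$\partial=\sum_i\nabla_i$, we have for $n\le N$
\[
 u_n^*\big((2\omega(0)+\cA_\omega)F\big)+\mathcal B_n^\omega(F)-\omega(0)r_n(F)
 =-u_n^*\big(\overline{\mathsf K}_\omega\cdot\partial F\big).
\]
\end{lemma}

Finally we realize the fields as processes in $t$. Let
$C_t=C^0_\infty+1-\int_t^\infty k_s\,ds$. This is $C_t^0$ plus a constant that
tends to $1$. Let $m_t=-\frac1\pi C_t^0(K_gv_g)$, so that
$\partial_tm_t=O_g(e^{-2t})$ in every $C^j$ norm. Let $\dot C_t$ be the operator
on $L^2(v_g)$ with kernel $k_t$ for $t\ge n_0$, and with kernel $C_{n_0}$ for
$n_0-1\le t<n_0$. Under $\P$, let $B$ be a cylindrical Brownian motion on
$L^2(v_g)^2$ with filtration $(\cF_t)$. For fixed $(c,y)$ and $t\ge n_0$, put
\[
 (\varphi_t,Y_t)=(c+m_t,y)+\int_{n_0-1}^t\dot C_s^{1/2}dB_s,\qquad
 h_t=\varphi_t-2t,\qquad E_t(x,q)=e^{\alpha h_t(x)+iq\beta Y_t(x)}.
\]
Let $\Q_T^{c,y}=\exp\big(\int\mathcal U_\lambda(h_T,Y_T)\,dv_T\big)\P$. We use
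the same symbol for its image under $(\varphi_T,Y_T)$. The Cameron--Martin
theorem gives
\begin{equation}\label{eq-disint}
 \mathsf p_T(\bar\varphi-c,\bar Y-y)\,e^{2\chi\bar\varphi}\,\nu_{g,T}
 =Z_{0,T}\,\Q_T^{c,y}.
\end{equation}
Here $\mathsf p_T$ is the Gaussian density on the cylinder with variance
$C_T-C^0_T$, and the constants $Z_{0,T}$ converge to some $Z_0>0$.

\subsection{A localized change of measure}

Let $E_{t,x}$ be $E_t$ read in $g_t$-normal coordinates at $x$. For $t\le T$,
define
\[
 \cV_t(x)=\sum_{n\le N}\lambda^nu_n(T-t)\big(E_{t,x}^{\otimes n}\big)
 -\gamma_*\lambda^Nh_t(x)_-^2e^{2h_t(x)},\qquad
 M_t=\int\big(1+(h_t)_-\big)e^{2h_t}dv_t .
\]
By the symmetries of the kernels, $\cV_t(x)$ is real and does not depend on the
frame. The density of $\Q_T=\Q^{c,y}_T$ is $\exp(\int\cV_Tdv_T-M_T)$. We call
this the \emph{bare scheme}.

We treat at the same time a \emph{stationary scheme}. In it, $u_n(T-t)$ is
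replaced by $u_n^*$, and $\Q_T$ has density
\begin{equation}\label{eq-stat}
 \Theta(\mathsf S_T)\exp\Big(\int\cV_T\,dv_T-M_T\Big),\qquad
 \mathsf S_T:=\int\Big(\sum_{j\le2N+4}|\nabla^jE_T|_{g_T}^2\Big)^{\theta/2}dv_T .
\end{equation}
Here $\Theta$ is smooth, takes values in $[0,1]$, equals $1$ near $0$ and is
supported in $[0,\delta_1]$. By Sobolev's inequality we can fix $\delta_1>0$ so
that $\mathsf S_T\le\delta_1$ forces $|\nabla^jE_T|_{g_T}<1$ for $j\le2N+2$.

Let $\fs_t(x)$ be the maximum of $|\nabla^jE_t|_{g_t}$ over $j\le2N+2$ and over
the closed $g_t$-ball of radius $N$ about $x$. Define
\[
 I_t(x)=\one\{\fs_s(x)<1\text{ for all }s\in[\lfloor t\rfloor,t]\},\qquad
 V_t=\int I_t\cV_t\,dv_t .
\]
For integers $n\in[n_0,T]$, set
\[
 \sigma_n(x)=1\wedge\sup_{n\le t\le(n+1)\wedge T}\|E_t\|_{t,x},\qquad
 \cN_n=\int\sigma_n^\theta\,dv_n,\qquad\cK_n=\int\sigma_n\,dv_g,
\]
and $\cN=\sum_n\cN_n$. H\"older's inequality gives
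\begin{equation}\label{eq-K}
 \cK_n\lesssim_ge^{-2n/\theta}\cN_n^{1/\theta}.
\end{equation}
If $\sigma_n$ equals $1$ somewhere, then it equals $1$ on a unit ball of
$g_{n+1}$. Hence there is $\delta_0>0$ such that
\begin{equation}\label{eq-delta0}
 \cN_n<\delta_0\quad\Longrightarrow\quad\sigma_n<1\text{ everywhere}.
\end{equation}

For each $x$, the process $e^{2t}\cV_t(x)$ is a continuous semimartingale.
Integrate its martingale part against $I_t(x)\,dv_g(x)$. The result is a
martingale whose quadratic variation is bounded on $[n_0,T]$. Let
$\mathcal E_t$ be its stochastic exponential, and put
\[
 \tP=\mathcal E_T\P,\qquad\rho_t=e^{V_t-M_t}/\mathcal E_t,\qquad
 \rho=d\Q_T/d\tP .
\]
Under $\tP$, the field $(h_t,Y_t)$ has an additional drift $b_t$. It is obtained
by applying $k_t$ to $\int I_t(x)D\cV_t(x)\,dv_t(x)$, where $D$ is the
derivative with respect to the fields.

\begin{lemma}\label{lem-girsanov}
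The following bounds hold in both schemes if $\lambda_0$ is small.
\begin{enumerate}[label=(\roman*)]
\item $\|b_t\|_{t,x}\lesssim|\lambda|$ and
$|b_t(x)|\lesssim|\lambda|\,\sigma_{\lfloor t\rfloor}(x)$.
\item For an integer $S\ge n_0$ and $t\in[S,T]$,
\[
 \big|\ln(\rho_t/\rho_S)+M_t-M_S\big|
 \lesssim|\lambda|\sum_{S\le n\le t}(\cN_n+C_g\cK_n).
\]
A term with $n=t$ can be omitted if $I_t\equiv1$.
\item $\rho\le C_g\exp(C|\lambda|\cN-M_T/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $\fs_t(x)\le1$, the function $\cV_t(x)$, its drift, and its derivative in
any direction of bounded $C^{2N}$ norm are all $O(|\lambda|\fs_t(x))$. Since
$k_t$ is smooth and has range one, this proves (i).

\step1 By It\^o's formula and the stochastic Fubini theorem,
$V_t-\ln\mathcal E_t$ has finite variation. Its jumps come from $I_t$. For each
$x$ there are at most two of them in $[n,n+1)$. They occur when
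$\fs_t(x)\le1$, and only if $\sigma_n(x)=1$ or, for a jump at time $n$,
$\sigma_{n-1}(x)=1$. Their total contribution is therefore within the bound
in (ii).

\step2 Between jumps, the time derivative is the sum of
\begin{equation}\label{eq-single}
 \int I_t(x)\,\mathrm{drift}\big(e^{2t}\cV_t(x)\big)\,dv_g(x)
\end{equation}
and
\begin{equation}\label{eq-pair}
 \frac12\iint I_t(x)I_t(x')\,
 \big\langle D\cV_t(x)\otimes D\cV_t(x'),k_t\big\rangle\,dv_t(x)\,dv_t(x').
\end{equation}
The covariation rate of $E_t(x_i,q_i)$ and $E_t(x_j,q_j)$ is
$J_{ij}k_t(x_i,x_j)$ times their product. By Lemma~\ref{lem-kernel}, the drift
of $e^{2t}E_{t,x}^{\otimes n}$ is thus $e^{2t}\cA E_{t,x}^{\otimes n}$, up to a
relative error $O_g(e^{-2t})$. Now use \eqref{eq-flow}. The term $r_N$ cancels,
because $\cL(h^2e^{2h})=e^{2h}$. So the density of \eqref{eq-single} with
respect to $v_t$ is
\begin{equation}\label{eq-single2}
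 I_t(x)\Big[-\sum_{n\le N}\lambda^n\mathcal B_n\big(E_{t,x}^{\otimes n}\big)
 +O_g\big(|\lambda|e^{-2t}\fs_t(x)\big)\Big].
\end{equation}

Expand \eqref{eq-pair} in powers of $\lambda$. By \eqref{eq-exps} and
$\theta<N+1$, the terms of order larger than $N$ are
$O(|\lambda|\cN_{\lfloor t\rfloor})$. These include all terms that contain
$\gamma_*$. In the term that pairs $u_j$ and $u_{j'}$ with $j+j'=n\le N$,
substitute
\[
 x=\exp_z(j'\zeta/n),\qquad x'=\exp_z(-j\zeta/n),\qquad|\zeta|\le N,
\]
with the exponential map of $g_t$. The Jacobian is $1+O_g(e^{-2t})$. With
parallel frames, the normal coordinates at $x$, $x'$ and $z$ differ by
translations, up to $O_g(e^{-2t})$ in every $C^j$ norm.

If $\sigma_{\lfloor t\rfloor}(z)<1$, then $I_t(x)=I_t(x')=I_t(z)=1$. The
$\zeta$-integrals then reproduce $\mathcal B_n$ and cancel \eqref{eq-single2}
at $z$, up to $O_g(|\lambda|e^{-2t}\sigma_{\lfloor t\rfloor}(z))$. If
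$\sigma_{\lfloor t\rfloor}(z)=1$, every term that is present is
$O(|\lambda|)$. Integrating over $z$ and $t$ proves (ii).

\step3 Where $I_T=0$ we have $\sigma_{\lfloor T\rfloor}=1$. In the bare scheme,
$|\cV_T|\lesssim|\lambda|(1+e^{2h_T})$ everywhere, since $N\alpha\le2$. In the
stationary scheme, $|\cV_T|\lesssim|\lambda|$ on the support of $\Theta$. In
both cases $\rho\le\rho_T\,e^{C|\lambda|(\cN+M_T)}$. Also $|V_{n_0}|\le C_g$.
By \eqref{eq-K} and Young's inequality, $C_g\sum_n\cK_n\le\cN+C_g'$. Thus (iii)
follows from (ii).
\end{proof}

From now on, $\lambda_0$ is so small and $n_0$ so large that
\begin{equation}\label{eq-drift}
 \|b_t\|_{t,x}+\|\partial_tm_t\|_{t,x}\le\beta/2<1 .
\end{equation}

\subsection{Exponential moments of the cell count}

Define
\[
 f(h)=1\wedge e^{ah},\qquad\psi(h)=e^{2h}\int_h^\infty(r-h)e^{-2r}f(r)\,dr .
\]
Since $2<a<4$, we have
\begin{equation}\label{eq-psi}
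 \cL\psi=f/2,\qquad\psi\asymp1\wedge(1+h_-)e^{2h},\qquad
 |\psi'|+|\psi''|\lesssim\psi,\qquad\psi^2\lesssim f .
\end{equation}
Put $\ff_t=\int f(h_t)\,dv_t$ and $\Psi_t=\int\psi(h_t)\,dv_t$. Then
$\ff_n\le\cN_n$ and $\ff_t\lesssim\Psi_t\lesssim M_t$.

\begin{proposition}\label{prop-main}
There are $\lambda_0,\eta_0>0$, depending only on $\beta$ and $\varrho$, such
that in both schemes, for all $c,y$ and all $n_0\le S\le T$,
\[
 \tE[\rho^p]\le C_g,\qquad
 \int e^{\eta_0(\cN+\Psi_S)+M_T/4}\,d\Q_T\le C_g .
\]
\end{proposition}

We use F\"ollmer's description of relative entropy \cite{Fol85}. Let $\P'$ have
an $\cF_T$-measurable density with respect to $\tP$ that is bounded above and
away from zero. Then the Brownian motion of $\tP$ equals $B'+\int w_t\,dt$,
where $B'$ is a $\P'$-Brownian motion and $w$ is adapted. The entropy of $\P'$
relative to $\tP$ is $\frac12\E'\|w\|^2$, where
$\|w\|^2=\int_{n_0-1}^T\|w_t\|_{L^2}^2dt$.

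Write
\[
 \mathsf X_t=\int_{n_0-1}^t\dot C_s^{1/2}dB'_s,\qquad
 U_t=\int_{n_0-1}^t\dot C_s^{1/2}w_s\,ds .
\]
Let $\Gamma_*$ be the $C^{2N+4}(g)$ norm of $\mathsf X_{n_0}+(m_{n_0},0)$. It
has a Gaussian tail, so
\begin{equation}\label{eq-init}
 \sum_{n\ge S}v_n(\Sigma)\,\P'(\Gamma_*>e^n)\le
 \varepsilon_S:=C_g\exp(-e^{2S}/C_g).
\end{equation}

\begin{lemma}\label{lem-count}
There are nonnegative random variables $\Xi_{m,n}$ and $\Upsilon_n$ with
\[
 \cN_n\le\sum_{m=n_0}^n\Xi_{m,n}+\Upsilon_n+Cv_n(\Sigma)\one_{\{\Gamma_*>e^n\}},
\]
such that $\E'[\Xi_{m,n}\,|\,\cF_m]\lesssim e^{-2(n-m)}\ff_m$ and
$\sum_n\Upsilon_n\lesssim\|w\|^2$. Moreover, for an integer $S\ge n_0$, an
event $A\in\cF_S$ and a stopping time $\tau\in[S,T]$,
\begin{equation}\label{eq-discrete}
 \E'\Big[\one_A\sum_{S\le n\le\tau}\ff_n\Big]\lesssim
 \E'\Big[\one_A\Big(\int_S^\tau\ff_t\,dt+\ff_\tau+\|w\|^2\Big)\Big].
\end{equation}
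\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-main} admitting Lemma~\ref{lem-count}]
Under $\P'$, the drift of $\Psi_t$ is
\[
 \int\Big(\tfrac12f(h_t)+\psi'(h_t)\,(b_t+\dot U_t)^{(1)}\Big)dv_t
 +O_g(e^{-2t})\Psi_t,
\]
where the superscript denotes the first component. By \eqref{eq-exps} and
Lemma~\ref{lem-girsanov}(i),
$|\psi'b_t|\lesssim|\lambda|\sigma_{\lfloor t\rfloor}^\theta$. By
\eqref{eq-psi}, $|\psi'\dot U_t|\le f/4+C|\dot U_t|^2$. Also
$\int|\dot U_t|^2dv_t\lesssim\|w_t\|_{L^2}^2$, since $\|\dot C_t\|\lesssim
e^{-2t}$. The last term of the drift is removed by an integrating factor, which
lies in $[\frac12,2]$ when $n_0$ is large. Hence
\[
 \E'\Big[\Psi_S+\int_S^T\ff_t\,dt\Big]\lesssim
 \E'\big[\Psi_T+\|w\|^2+|\lambda|\cN\big].
\]
On the other hand, Lemma~\ref{lem-count} and \eqref{eq-init} give
\[
 \E'\cN\lesssim\E'\Big[\int_{n_0}^T\ff_t\,dt+\Psi_T+\|w\|^2\Big]+C_g .
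\]
For fixed $T$ the variable $\cN$ is bounded. So for small $\lambda_0$ we can
absorb $|\lambda|\E'\cN$ and obtain
\[
 \E'[\cN+\Psi_S]\le C_1\E'\big[\Psi_T+\|w\|^2\big]+C_g .
\]
Let $H=2\eta_0(\cN+\Psi_S-C_1\Psi_T)$ with $4\eta_0C_1\le1$, and choose $\P'$
proportional to $e^H\tP$. Then
\[
 \ln\tE[e^H]=\E'\big[H-\tfrac12\|w\|^2\big]\le C_g .
\]
Decrease $\eta_0$ so that $2\eta_0C_1\Psi_T\le M_T/4$. Both claims now follow
from Lemma~\ref{lem-girsanov}(iii), once $pC\lambda_0\le\eta_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-count}]
Set $w_t=0$ for $t>T$. Define
\[
 \Gamma_n(x)=\sup_{n\le t\le n+1}\|\mathsf X_t-\mathsf X_n\|_{n,x},\qquad
 D_n(x)=\int_n^{n+1}\|\dot U_t\|_{n,x}\,dt,\qquad D_n'(x)=\|U_n\|'_{n,x}.
\]
The variable $\Gamma_n(x)$ is independent of $\cF_n$. By
Lemma~\ref{lem-kernel} and the inequalities of Sobolev and Doob, its mean is
bounded. As the supremum of a Gaussian process, it therefore has a Gaussian
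tail, uniformly in $n$ and $x$.

\step1 We bound the effect of $w$. We claim that
\begin{equation}\label{eq-control}
 \sum_{n_0\le n\le T}\int\big(D_n^2+\one_{\{D_n'>1\}}\big)\,dv_n\lesssim\|w\|^2 .
\end{equation}
The spectral theorem and elliptic regularity give
$\|\nabla^j\dot U_t\|_{L^2(g)}\lesssim e^{(j-1)t}\|w_t\|_{L^2}$. This holds for
$j\ge0$ if $t\ge n_0$, and for $j\ge1$ if $t<n_0$. With Sobolev's inequality it
proves the part of \eqref{eq-control} that concerns $D_n$.

Write $\mathsf w_m^2=\int_m^{m+1}\|w_t\|_{L^2}^2dt$. For $j\ge2$,
\[
 e^{(1-j)n}\|\nabla^jU_n\|_{L^2(g)}\lesssim\sum_{m<n}e^{m-n}\mathsf w_m,\qquad
 e^n\|U_T-U_n\|_{L^2(g)}\lesssim\sum_{m\ge n}e^{n-m}\mathsf w_m .
\]
The squares of both quantities thus sum over $n$ to $O(\|w\|^2)$. Let $O$ be
the $g_n$-ball of radius $6N$ about $x$. The Sobolev and Poincar\'e
inequalities, with all norms taken in $g_n$, give
\[
 D_n'(x)\lesssim\sum_{j=2}^{2N+6}\|\nabla^jU_n\|_{L^2(O)}
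 +\|U_n-U_T\|_{L^2(O)}+\|\nabla U_T\|_{L^1(O)} .
\]
The first two terms are handled by Chebyshev's inequality. The third is at most
$Ce^{-n}\mathsf M(x)$, where $\mathsf M$ is the maximal function of
$|\nabla U_T|_g$ over balls of $g$-radius at most $6Ne^{-n_0}$. A geometric sum
and the maximal inequality give
\[
 \sum_ne^{2n}v_g(C\mathsf M>e^n)\lesssim\int\mathsf M^2dv_g
 \lesssim\|\nabla U_T\|_{L^2(g)}^2\le2\pi\|w\|^2 .
\]
The last inequality holds because $\Delta C_T\le2\pi$. This proves
\eqref{eq-control}.

\step2 We bound the effect of the noise. Fix $x$ and put
$G_n=\sum_{m=n_0}^ne^{m-n}\Gamma_m$. We have
$\|E_t\|_{t,x}\lesssim\exp(\alpha h_t(x)+C\|(h_t,Y_t)\|'_{t,x})$. Split the
field into its increments over unit time intervals and use \eqref{eq-drift}.
This gives
\begin{equation}\label{eq-sigma}
 \sigma_n\lesssim\exp\big(\alpha h_n+C(G_n+D_n+D_n'+e^{-n}\Gamma_*)\big).
\end{equation}
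Consequently
\[
 \sigma_n^\theta\lesssim D_n^2+\one_{\{D_n'>1\}}+\one_{\{\Gamma_*>e^n\}}
 +1\wedge\big(f(h_n)e^{CG_n}\big).
\]
It remains to bound the last term. Note that
$G_n\lesssim\max_\ell e^{-3\ell/4}\Gamma_{n-\ell}$. If this maximum is at most
$1$, the term is $O(f(h_n))$, and we put it in $\Xi_{n,n}$.

Otherwise let $\ell$ attain the maximum, and let $m=n-\ell$. Then
$\Gamma_m>e^{3\ell/4}$ and $G_n\lesssim\Gamma_m$. Apart from $\dot U$, the
drift of $h$ is negative, so
\[
 f(h_n)\le f(h_m)\exp\Big(a\sum_{m\le i<n}(\Gamma_i+D_i)\Big).
\]
We distinguish whether $\sum_{m\le i<n}D_i$ exceeds $e^{5\ell/4}$ or not, and
use the Cauchy--Schwarz inequality in the first case. The term is then at most
\[
 \ell e^{-5\ell/2}\sum_{m\le i<n}D_i^2
 +f(h_m)\exp\Big(ae^{5\ell/4}+C\sum_{m\le i\le n}\Gamma_i\Big)
 \one_{\{\Gamma_m>e^{3\ell/4}\}} .
\]
Sum this over $\ell$ and integrate against $v_n$. Since
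$v_n\le e^{2\ell}v_i$ and $\sum_\ell\ell^2e^{-\ell/2}<\infty$, the first part
sums over $n$ to $O(\|w\|^2)$. We put it in $\Upsilon_n$, together with the
terms in \eqref{eq-control}. We put the second part in $\Xi_{m,n}$. By the
independence and the Gaussian tails of the $\Gamma_i$, its conditional
expectation is at most
\[
 C\,\ff_m\exp\big(C\ell+ae^{5\ell/4}-e^{3\ell/2}/C\big)\lesssim e^{-2\ell}\ff_m .
\]

\step3 We prove \eqref{eq-discrete}. Choose $C_2$ with
$\P'(\Gamma_n(x)\le C_2)\ge\frac12$. For $t\in[n,(n+1)\wedge T]$ we have
$|h_t-h_n|\le3+\Gamma_n+D_n$. Therefore, on $\{n\le\tau\}$,
\[
 f(h_n)\one_{\{\Gamma_n\le C_2\}}\lesssim
 \int_n^{(n+1)\wedge\tau}f(h_t)\,dt+f(h_\tau)\one_{\{\tau<n+1\}}+D_n^2 .
\]
The event $A\cap\{n\le\tau\}$ belongs to $\cF_n$. Take expectations on it,
integrate against $v_n$ and sum over $n$.
\end{proof}

\section{Removal of the cutoff}

\subsection{The contribution of fine scales}\label{sec-fine}

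For an integer $S\in[n_0,T]$ and $\eta\in(0,1)$, define
\[
 A_{S,\eta}=\Big\{\max h_S<0,\ \ \int e^{2h_S}dv_S\le\eta,\ \
 \ff_m\le\eta e^{S-m}\text{ for all integers }m\in[n_0,S]\Big\}.
\]
Let $\tau=T\wedge\inf\{t\ge S:\max h_t=0\}$. Let $\cN'$ and $\cK'$ be the sums
of $\cN_n$ and $\cK_n$ over $S\le n\le\tau$.

\begin{lemma}\label{lem-tail}
If $\lambda_0$ is small, then
$\tE[\one_{A_{S,\eta}}\cN']\lesssim\eta+\varepsilon_S$. Moreover, the following
holds on $A_{S,\eta}$.
\begin{enumerate}[label=(\roman*)]
\item Up to an error $O_g(\cN'+\cK')$, the difference $M_\tau-M_S$ is the
increment of a $\tP$-martingale with quadratic variation $O(\cN')$.
\item If $\cN'<\delta_0$, then $\tau=T$, $\mathsf S_T\lesssim\cN'$, and
\[
 \big|\ln(\rho_T/\rho_S)+M_T-M_S\big|\lesssim_g\cN'+\cK' .
\]
In this case $\rho=\rho_T$ in the bare scheme and
$\rho=\Theta(\mathsf S_T)\rho_T$ in the stationary scheme.
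\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=A_{S,\eta}$ and let $\psi_+(h)=e^{2h}-\frac12e^{ah}$. For $h\le0$ we
have $\psi_+\asymp e^{2h}$, $|\psi_+'|+|\psi_+''|\lesssim\psi_+$ and
$\cL\psi_+=-\frac14(a-2)^2f$. Apply It\^o's formula to
$\int\psi_+(h_t)\,dv_t$ on $[S,\tau]$, and bound the error terms as in the
proof of Proposition~\ref{prop-main}. We obtain
\[
 \tE\Big[\one_A\Big(\ff_\tau+\int_S^\tau\ff_t\,dt\Big)\Big]
 \lesssim\eta+|\lambda|\,\tE[\one_A\cN'].
\]
Now use Lemma~\ref{lem-count} with $w=0$. In the term
$\one_{A\cap\{n\le\tau\}}\Xi_{m,n}$, enlarge the event to $A\cap\{m\le\tau\}$
if $m\ge S$, and to $\{\ff_m\le\eta e^{S-m}\}$ if $m<S$. Both events lie in
$\cF_m$. The terms with $m<S\le n$ contribute at most
$C\eta\sum e^{-2(n-m)}e^{S-m}\lesssim\eta$. The others are bounded by
\eqref{eq-discrete}. Altogether,
\[
 \tE[\one_A\cN']\lesssim\eta+\varepsilon_S+|\lambda|\,\tE[\one_A\cN'],
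\]
and the last term can be absorbed.

For (i), note that $\cL((1-h)e^{2h})=0$. The remaining drift terms are bounded
by \eqref{eq-exps} and Lemma~\ref{lem-girsanov}(i). The quadratic variation has
rate at most $C\int(1-h_t)^2e^{4h_t}dv_t\lesssim\ff_t$. For (ii),
\eqref{eq-delta0} shows that $\tau=T$, that $I_t\equiv1$ on $[S,T]$, and that
$\mathsf S_T\lesssim\cN_{\lfloor T\rfloor}$. It remains to apply
Lemma~\ref{lem-girsanov}(ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm-exist}}\label{sec-pf1}

\begin{proof}[Proof of Theorem~\ref{thm-exist}: Convergence]
We prove \eqref{eq-conv} in both schemes, with the same limit. In the first two
steps $(c,y)$ is fixed.

\step1 The event $A_{S,\eta}$ is likely for most $S$. Let
$\mathcal Z_S=\sum_{m\le S}e^{m-S}\cN_m$, so that
$\sum_S\mathcal Z_S\lesssim\cN$. If $\mathcal Z_S<\eta\wedge\delta_0$, then the
first and third conditions of $A_{S,\eta}$ hold. In that case, splitting at
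height $-j$ gives
\[
 \int e^{2h_S}dv_S\lesssim\Psi_S/j+e^j\mathcal Z_S\qquad(j\ge1).
\]
Let $\mathrm{Av}$ denote the average over $n_1\le S<2n_1$, and let $T\ge2n_1$.
Proposition~\ref{prop-main} and Markov's inequality yield
\begin{equation}\label{eq-average}
 \mathrm{Av}\,\Q_T(A_{S,\eta}^c)\lesssim_g
 \frac1{j\eta}+\frac{e^j}{n_1(\eta\wedge\delta_0)} .
\end{equation}
For fixed $\eta$, the left side thus tends to $0$ as $n_1\to\infty$, uniformly
in $T$.

\step2 Under $\tP$, the difference $(\varphi_T,Y_T)-(\varphi_S,Y_S)$ has two
parts. The first is Gaussian and tends to $0$ in $H^{-2}$ as $S\to\infty$,
uniformly in $T$. The second is $\int_S^Tb_t\,dt$, whose $L^1$ norm is
$O(\cK')$ if $\tau=T$. Recall that $L^1\subset H^{-2}$. Fix $\delta>0$. By
Lemma~\ref{lem-tail} and \eqref{eq-K}, for $\eta$ small and $S$ large,
\[
 \tP\Big(A_{S,\eta}\cap\big\{|\ln(\rho/\rho_S)|+\mathsf S_T
 +\|(\varphi_T,Y_T)-(\varphi_S,Y_S)\|_{H^{-2}}>\delta\big\}\Big)\le\delta
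\]
uniformly in $T\ge S$. Let $F$ be $1$-Lipschitz with $|F|\le1$. For $L\ge1$ and
large $n_1$ we deduce
\begin{equation}\label{eq-cauchy}
 \Big|\Q_T(F)-\mathrm{Av}\,\tE\big[(\rho_S\wedge L)\one_{A_{S,\eta}}
 F(\varphi_S,Y_S)\big]\Big|
 \lesssim_gL^{1-p}+L\delta+\mathrm{Av}\,\Q_T(A_{S,\eta}^c).
\end{equation}
The right side is made arbitrarily small by choosing $L,\delta,\eta,n_1$ in
this order.

The expectation on the left equals
\[
 \E\big[(e^{V_S-M_S}\wedge L\mathcal E_S)\,\one_{A_{S,\eta}}F(\varphi_S,Y_S)\big].
\]
It depends on $T$ only through the kernels $u_n(T-t)$ with $t\le S$. These
converge in norm to $u_n^*$. Hence $V_S$ converges uniformly and
$\mathcal E_S$ converges in $L^1(\P)$, each to its value in the stationary
scheme. It follows that $\Q_T$ is Cauchy in the bounded Lipschitz metric. So it
converges weakly to a limit $\Q^{c,y}$, which is the same in both schemes. The
same estimates and H\"older's inequality show that
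\begin{equation}\label{eq-S0}
 \Q_T(\mathsf S_T>\delta)\longrightarrow0\qquad\text{for every }\delta>0 .
\end{equation}

\step3 We integrate over the zero mode. By Proposition~\ref{prop-main}, the
mass of $\Q_T^{c,y}$ is bounded uniformly in $c$. Let $c$ be large and
$t=T\wedge\sqrt c$. Under $\tP$, the variable $h_t(x)-c$ is a centered Gaussian
of variance at most $t+C_g$, plus a term bounded by $3t+C_g$. So the event that
$h_t<c/2$ on half of the area has $\tP$-probability at most
$C_ge^{-c^{3/2}/C_g}$. Outside this event, either $t=\sqrt c$ and
$\Psi_t\gtrsim_ge^{2\sqrt c}$, or $t=T$ and $M_T\gtrsim_ge^c$. By both bounds
of Proposition~\ref{prop-main}, the mass of $\Q_T^{c,y}$ decays faster than any
exponential as $c\to+\infty$, uniformly in $T$.

Integrate \eqref{eq-disint} against $e^{\vartheta c}dc\,dy$. The left side
becomes $e^{(2\chi+\vartheta)\bar\varphi}\nu_{g,T}$ times a constant with a
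positive limit. Dominated convergence gives \eqref{eq-conv}. The limits for
different $\vartheta$ are consistent, as one sees on test functions supported
where $\bar\varphi$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exist}: The expansion \eqref{eq-small}]
By \eqref{eq-disint}, the left side of \eqref{eq-small} is
$Z_0\lim_T\Q^{c,y}_T(1)$. We use the bare scheme and let $c\to-\infty$, with
$S=\lceil\ln|c|\rceil$ and $\eta=e^{a_1c}$. All bounds are uniform in $T\ge S$.
Let
\[
 A'=\big\{\|E_t\|_{t,x}\le e^{\alpha c+|c|^{3/4}}
 \text{ for all }x\text{ and all }t\in[n_0,S]\big\}.
\]
For large $|c|$ we have $A'\subset A_{S,\eta}$. The suprema of the Gaussian
fields and of their derivatives up to time $S$ have mean and variance $O_g(S)$.
So the complement of $A'$ has probability at most $e^{-|c|^{5/4}}$ under both
$\P$ and $\tP$.

Lemma~\ref{lem-tail} gives $\tE[\one_{A'}\cN']\lesssim_ge^{a_1c}$. By
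\eqref{eq-sigma} with $w=0$, \eqref{eq-drift} and the Cauchy--Schwarz
inequality,
\[
 \tE[\sigma_n(x)]\lesssim_ge^{\alpha c+\alpha^2n-\alpha(2-\beta/2)n}
 =e^{\alpha c-\alpha\beta n/2}.
\]
Hence $\tE[\cK']=o(e^{\alpha c})$. On $A'$ we have $M_S=o(e^{\alpha c})$, and
$\rho_S\le2$ by Lemma~\ref{lem-girsanov}(ii). Lemma~\ref{lem-tail}(i) now gives
$\tE[\one_{A'}M_\tau]=o(e^{\alpha c})$.

On $A'\cap\{\cN'<\delta_0\}$, Lemma~\ref{lem-tail}(ii) gives
$|\rho-\rho_S|\lesssim_g\cN'+\cK'+M_\tau+M_S$. The complement of this event has
$\tP$-probability $O_g(e^{a_1c})$. By H\"older's inequality and the choice of
$p$, its $\Q_T$-mass is $o(e^{\alpha c})$. Therefore
\[
 \Q_T(1)=\tE[\rho_S\one_{A'}]+o(e^{\alpha c})
 =\E\big[e^{V_S-M_S}\one_{A'}\big]+o(e^{\alpha c}).
\]
On $A'$, all terms of order at least two in $\lambda$ are $o(e^{\alpha c})$. A
Gaussian computation of the first order term, with
$\alpha^2-\beta^2=4\alpha-4$, gives
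\[
 \Q_T(1)=1+\lambda e^{\alpha c}\cos\beta y
 \int e^{\alpha m_S(x)+\frac12(\alpha^2-\beta^2)(C_S(x,x)-S)}dv_g(x)
 +o(e^{\alpha c}).
\]
Since $k_t(x,x)=1+O_g(e^{-2t})$, the integral has a positive limit as
$S\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-weyl}}\label{sec-pf2}

\begin{proof}
It suffices to consider bounded $F$ with two bounded continuous derivatives on
$H^{-2}\times H^{-2}$, invariant under $Y\mapsto Y+2\pi/\beta$, and vanishing
when $\|\varphi\|_{H^{-2}}$ is large. Put $g^s=e^{2s\omega}g$ for $s\in[0,1]$,
and write $\epsilon=e^{-T}$ and $\hat g=e^{2T}g^s$. Constants may now depend on
$g,\omega,F$ and $\Theta$.

We use the stationary scheme, with $\Theta$ supported in $[0,\delta_1/2]$.
Write the weight \eqref{eq-stat} for $g^s$ as $\Theta(\mathsf S)e^H$, a function
of $s$ and $(\varphi,Y)$. Define
\[
 \mathcal J_T(s)=\int F(\varphi+2s\omega,Y)\,\Theta(\mathsf S)e^H\,dP_{g^s,T}.
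\]
By \S\ref{sec-pf1}, $\mathcal J_T(s)\to\int F(\varphi+2s\omega,Y)\,d\nu_{g^s}$.

\step1 We differentiate in $s$ by Gaussian interpolation. Lemma~\ref{lem-kernel}
gives the derivative of the covariance. The terms $\phi\otimes1$ and
$1\otimes\phi$ produce total derivatives in $c$ or $y$, which integrate to
zero.

Since $K_{g^s}v_{g^s}=(K_g+s\Delta\omega)v_g$, the curvature factor contributes
$-\frac1\pi\int\varphi\,\Delta\omega\,dv_g$. Gaussian integration by parts turns
this into the derivative in the direction
$-2\varrho(\Delta_{\hat g})\omega=-2\omega+O(\epsilon^2)$. A constant direction
again contributes nothing. We let all derivatives act on the curvature factor
as well, and use $k_T^\omega(K_{g^s}v_{g^s})=O(\epsilon^2)$. The result is
\[
 \mathcal J_T'(s)=\int\big(\mathcal G+\mathsf a_s+O(\epsilon^2)\big)
 \big[F(\varphi+2s\omega,Y)\,\Theta(\mathsf S)e^H\big]\,dP_{g^s,T},
\]
where
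\[
 \mathcal G=\partial_s+\tfrac12\langle k_T^\omega,D_\varphi^2+D_Y^2\rangle
 +\langle-2\omega+O(\epsilon^2),D_\varphi\rangle,\qquad
 \mathsf a_s=\frac2\pi\int\omega\,(K_g+s\Delta\omega)\,dv_g .
\]
The error in the drift is $O(\epsilon^2)$ in every $C^j(\hat g)$ norm.

\step2 We claim that on $\{\mathsf S\le\delta_1\}$,
\begin{equation}\label{eq-defect}
 |e^{-H}\mathcal Ge^H|\lesssim\mathsf S+\epsilon^{2/\theta}.
\end{equation}
Let $\mathsf n(x)<1$ be the $C^{2N+2}(\hat g)$ norm of $E_T$ on the ball of
radius $5N$ about $x$. The inequalities of Sobolev and H\"older give
\[
 \int\mathsf n^\theta dv_{\hat g}\lesssim\mathsf S,\qquad
 \epsilon^2\int\mathsf n\,dv_{\hat g}\lesssim\epsilon^{2/\theta}.
\]
So a term with $v_{\hat g}$-density
$O(\mathsf n^\theta+\epsilon^2\mathsf n)$ is acceptable.

For $P(h)=(1-h)e^{2h}$ or $h^2e^{2h}$, we have
$\mathcal G\int P(h)\,dv_{\hat g}=\int\omega\,\cL P(h)\,dv_{\hat g}$ up to an
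acceptable error. This vanishes for the cosmological term, and gives the term
$-\omega(x)r_N$ for the counterterm with $\gamma_*$. The terms quadratic in
$DH$ are acceptable if they involve one of these two functions or have order
larger than $N$, by \eqref{eq-exps}.

For the remaining terms we use normal coordinates. In them, the variation of
the Christoffel symbols at $x$ is
$\xi\mapsto2(\nabla\omega\cdot\xi)\xi-|\xi|^2\nabla\omega$. Thus the point with
fixed coordinates $\xi$ moves with velocity
$-\mathsf K_{\omega_x}(\xi)+O(\epsilon^2)$ as $s$ varies. The area element
grows at rate $2\omega(x)$. Recenter the quadratic terms as in Step~2 of
Lemma~\ref{lem-girsanov}. By Lemmas~\ref{lem-kernel} and~\ref{lem-conformal},
the coefficient of $\lambda^n$ is, up to acceptable errors,
\[
 -\int u_n^*\big(\overline{\mathsf K}_{\omega_x}\cdot
 \partial E_{T,x}^{\otimes n}\big)\,dv_{\hat g}(x).
\]
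On $\mathcal X_n$, the vector $\overline{\mathsf K}_{\omega_x}$ is linear in
$\nabla\omega(x)$ and does not involve $\omega(x)$. Also,
$\partial E_{T,x}^{\otimes n}$ is the covariant derivative of
$E_{T,x}^{\otimes n}$ in $x$, up to $O(\epsilon^2\mathsf n)$. Integrate by
parts in $x$. Since $|\nabla^2\omega|_{\hat g}=O(\epsilon^2)$, the result is
acceptable. This proves \eqref{eq-defect}.

\step3 A variation of the fields multiplies $E_T$ by a function with bounded
derivatives. With the finite range of $k_T^\omega$, this shows that the terms in
which a derivative hits $\Theta(\mathsf S)$ are $O(\mathsf S)e^H$. On $F$, the
derivative $\partial_s$ cancels the drift $-2\omega$. The operator with kernel
$k_T^\omega$ has norm $O(\epsilon^2)$ on $L^2(v_g)$, and also from $L^\infty$ to
$C^j(\hat g)$. Moreover $DF\in H^2\subset L^\infty$, and the embedding
$L^2\subset H^{-2}$ is Hilbert--Schmidt. So the other terms in which a
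derivative hits $F$ are $O(\epsilon^{2/\theta})e^H$.

Let $\widetilde\Theta$ be an admissible cutoff equal to $1$ on the support of
$\Theta$. We have shown that
\[
 |\mathcal J_T'(s)-\mathsf a_s\mathcal J_T(s)|\lesssim
 \int\one_{\{\|\varphi\|_{H^{-2}}\le C\}}\big(\mathsf S+\epsilon^{2/\theta}\big)
 \widetilde\Theta(\mathsf S)e^H\,dP_{g^s,T}.
\]
By \eqref{eq-disint} and Proposition~\ref{prop-main}, the right side is bounded
uniformly in $s$ and $T$. By \eqref{eq-S0}, it tends to zero for each $s$.
Hence $\mathcal J_T(1)-e^{\int_0^1\mathsf a_sds}\mathcal J_T(0)\to0$. Finally,
$\int_0^1\mathsf a_s\,ds=\frac1\pi\int(|d\omega|^2+2K_g\omega)\,dv_g$.
\end{proof}

\appendix

\section{Proofs of the lemmas in Section~\ref{sec-prelim}}

\subsection{Proof of Lemma~\ref{lem-kernel}}

We use the wave equation to obtain finite range, as in \cite{Bau13}. For
$P=\Delta_t+\tau\omega$, the operator $\varrho(P)$ is a smooth superposition of
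the propagators $\cos(r\sqrt P)$ with $|r|\le1$. Finite propagation speed gives
the statement about the support. It also shows that, on a bounded set of
coordinates, the kernel depends only on the coefficients in a fixed larger set.

In normal coordinates, the metric is Euclidean up to $O_g(e^{-2t})$, and
$\omega=\omega_x+O_{g,\omega}(e^{-2t})$, in every $C^j$ norm. Transplant the
coefficients to a fixed large torus. There the Helffer--Sj\"ostrand formula, the
resolvent identity and elliptic regularity show that the kernel is a locally
Lipschitz function of the coefficients in smooth norms. So it suffices to treat
the plane with $\omega$ affine.

For constant $\omega$ the formula is the definition of $k$. Let $\omega$ be
linear. A translation changes $\omega$ by a constant, so the difference
$k^\omega(\xi,\xi')-k(\xi-\xi')\omega(\frac{\xi+\xi'}2)$ depends only on
$\xi-\xi'$. It is even in $\xi-\xi'$ because the kernel is symmetric. It is odd
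because $\omega(-\xi)=-\omega(\xi)$. Hence it vanishes.

For the last statement, let $F(z)=2\pi(\varrho(z)-1)/z$. Modulo terms
$\phi\otimes1+1\otimes\phi$, the covariance $C_t^0$ is the sum of the Green
function and the kernel of $F(\Delta_t)$. The Green function is conformally
invariant modulo such terms. Relative to the fixed measure $v_t$, the kernel of
the resolvent for $e^{2s\omega}g_t$ is that of $(\Delta_t-ze^{2s\omega})^{-1}$.
With $R=(\Delta_t-z)^{-1}$, its derivative at $s=0$ is
\[
 2zR\omega R=-2\,\partial_\tau|_{\tau=0}\,P(P-z)^{-1}.
\]
By functional calculus, the derivative of the kernel of $F(\Delta_t)$ is the
kernel of $-2\partial_\tau|_{\tau=0}\,PF(P)$, which is $k_t^\omega$.\qed

\subsection{Proof of Lemma~\ref{lem-flow}}

Fix $n$ and a charge vector $q$. Put
\[
 \kappa=2+\mathsf m_1(0)=\frac12\Big[(2-n\alpha)^2-\beta^2\Big(\sum_iq_i\Big)^2\Big],
 \qquad
 \Pi(x)=\exp\int_0^\infty\big(\mathsf m_1(e^{-r}x)-\mathsf m_1(0)\big)dr .
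\]
The function $\Pi$ is smooth, positive and $O(2)$-invariant, and $\Pi(0)=1$. We
have
\begin{equation}\label{eq-semigroup}
 e^{s\cA}F(x)=e^{\kappa s}\,\Pi(x)\,(F/\Pi)(e^{-s}x).
\end{equation}
In particular $\delta_qe^{s\cA}=e^{\kappa s}\delta_q$. For the $q$-component
$u$ of a kernel, let $u^\perp=u-u(\Pi)\delta_q$. Since $u$ is even, $u^\perp$
annihilates $\Pi$ times any affine function. The positions in $\mathcal X_n$
form a convex set, so Taylor's formula gives
\[
 \|u^\perp e^{s\cA}\|\lesssim e^{(\kappa-2)s}\|u\| .
\]

For $n=1$ we have $\kappa=0$, and $u_1$ is stationary. Let $2\le n\le N$, and
suppose that the kernels of lower order converge exponentially fast. Then so
does $\mathcal B_n(s)$. Note that $0\le2-n\alpha<\beta$.

If $q$ is not neutral, then $\kappa<0$. For this component we take $r_n=0$ and
\[
 u_n(s)=\int_0^s\mathcal B_n(r)\,e^{(s-r)\cA}dr .
\]
If $q$ is neutral, then $0\le\kappa<2$, with $\kappa=0$ exactly when
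$n\alpha=2$. Let $\mathsf r=\mathcal B_n(\infty)(\Pi)$ if $\kappa=0$, and
$\mathsf r=0$ otherwise. We take $r_n=\mathsf r\,\delta_q$ and
\[
 u_n(s)=\int_0^s\mathcal B_n(r)^\perp e^{(s-r)\cA}dr
 -\delta_q\int_s^\infty e^{-\kappa(r-s)}\big(\mathcal B_n(r)(\Pi)-\mathsf r\big)dr .
\]
In both cases \eqref{eq-flow} holds, the symmetries are preserved, and $u_n(0)$
has the required form. Moreover $u_n(s)$ converges exponentially fast. Letting
$s\to\infty$ in \eqref{eq-flow} shows that the limit is stationary.\qed

\subsection{Proof of Lemma~\ref{lem-conformal}}

For constant $\omega$ the right side vanishes, and the claim is the
stationarity of $u^*$. So let $\omega$ be linear, and let $d_n(F)$ be the left
side minus the right side. The vector field
$(\mathsf K_\omega(x_i)-\overline{\mathsf K}_\omega)_i$ is tangent to
$\{\sum x_i=0\}$. Hence $d_n$ is a compactly supported distribution on this
subspace. It is odd under $x\mapsto-x$. All identities below are tested on
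symmetric functions.

\step1 Write $\bar u(F)=\int_{\R^2}u(F(z+\cdot))\,dz$ for compactly supported
$F$. The field $\mathsf K_\omega(z+\cdot)$ is the sum of
$\mathsf K_{\omega(z+\cdot)}$, an infinitesimal rotation, and the translation
$\mathsf K_\omega(z)$. The kernels annihilate the rotation. Integration by parts
in $z$ turns the translation into the factor
$\operatorname{div}\mathsf K_\omega=2\omega(z)$.

Let $\mathsf W=\sum_n\lambda^n\mathsf W_n=\exp(\sum_{n\le N}\lambda^n\bar u_n^*)$,
a formal series for the symmetric tensor product. The terms of
$\mathsf m_\omega$ that couple two factors of this product are exactly those in
$\mathcal B^\omega$. Using the previous paragraph and stationarity, we get,
modulo $\lambda^{N+1}$,
\[
 \mathsf W\cA_1=\lambda^N\bar r_N,\qquad
 \mathsf W\cA_\omega=\mathsf W\cdot\sum_n\lambda^n(\bar d_n+\omega\bar r_n).
\]
Suppose that $d_j=0$ for $j<n$. Then
\begin{equation}\label{eq-W}
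 \mathsf W_n\cA_1=\bar r_n,\qquad\mathsf W_n\cA_\omega=\bar d_n+\omega\bar r_n .
\end{equation}

\step2 We have
$(\mathsf K_\omega(x)-\mathsf K_\omega(x'))\cdot(x-x')
=|x-x'|^2\,\omega(\frac{x+x'}2)$. Since $k$ is radial, it follows that
\[
 \sum_ix_i\cdot\nabla_i\mathsf m_\omega
 -\sum_i\mathsf K_\omega(x_i)\cdot\nabla_i\mathsf m_1=\mathsf m_\omega .
\]
As $\mathsf K_\omega$ is homogeneous of degree two, this gives
$\cA_\omega\cA_1-\cA_1\cA_\omega=\cA_\omega$. If $r_n\ne0$, then
$\mathsf m_1(0)=-2$ on its support. Integration by parts along the diagonal
therefore gives $\bar r_n\cA_\omega=0$ and
$(\omega\bar r_n)\cA_1=\omega\bar r_n$. By \eqref{eq-W},
\[
 \bar d_n\cA_1=\mathsf W_n\cA_\omega+\mathsf W_n\cA_1\cA_\omega-\omega\bar r_n
 =\bar d_n .
\]
Equivalently $d_n\cA=d_n$, and so $d_n(e^{s\cA}F)=e^sd_n(F)$.

On the other hand, $d_n$ is odd and $\Pi$ is even, so $d_n(\Pi)=0$ for each
charge vector. By \eqref{eq-semigroup}, each charge vector contributes
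$O(e^{(\kappa-1)s})$ to $d_n(e^{s\cA}F)$. Since $\kappa<2$, we conclude that
$d_n=0$. The lemma follows by induction on $n$.\qed

\begin{thebibliography}{DKRV16}

\bibitem[Bau13]{Bau13} R.~Bauerschmidt. A simple method for finite range
decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory
Related Fields} 157, 2013.

\bibitem[BG20]{BG20} N.~Barashkov and M.~Gubinelli. A variational method for
$\Phi^4_3$. \emph{Duke Math. J.} 169, 2020.

\bibitem[BG21]{BG21} N.~Barashkov and M.~Gubinelli. The $\Phi^4_3$ measure via
Girsanov's theorem. \emph{Electron. J. Probab.} 26, 2021.

\bibitem[BK87]{BK87} D.~Brydges and T.~Kennedy. Mayer expansions and the
Hamilton--Jacobi equation. \emph{J. Stat. Phys.} 48, 1987.

\bibitem[BRV26]{BRV26} B.~Bonnefont, H.~Rajam\"aki and V.~Vargas. Probabilistic
ultraviolet renormalization of the two-dimensional Sine-Gordon model.
arXiv:2610.32927, 2026.

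\bibitem[CHM25]{CHM25} X.~Chen, Y.~Huang and H.~Ma. Left tail of the derivative
martingale in a Gaussian BRW in the entire subcritical regime.
arXiv:2508.11983, 2025.

\bibitem[DH00]{DH00} J.~Dimock and T.~R.~Hurd. Sine-Gordon revisited.
\emph{Ann. Henri Poincar\'e} 1, 2000.

\bibitem[DKRV16]{DKRV16} F.~David, A.~Kupiainen, R.~Rhodes and V.~Vargas.
Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.} 342,
2016.

\bibitem[DRSV14]{DRSV14} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas.
Critical Gaussian multiplicative chaos: convergence of the derivative
martingale. \emph{Ann. Probab.} 42, 2014.

\bibitem[F\"ol85]{Fol85} H.~F\"ollmer. An entropy approach to the time reversal
of diffusion processes. \emph{Lecture Notes in Control and Inform. Sci.} 69,
1985.

\bibitem[GRV19]{GRV19} C.~Guillarmou, R.~Rhodes and V.~Vargas. Polyakov's
formulation of $2d$ bosonic string theory. \emph{Publ. Math. IH\'ES} 130, 2019.

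\bibitem[HK93]{HK93} E.~Hsu and D.~Kutasov. The gravitational sine-Gordon
model. \emph{Nuclear Phys. B} 396, 1993.

\bibitem[KKK02]{KKK02} V.~Kazakov, I.~Kostov and D.~Kutasov. A matrix model for
the two-dimensional black hole. \emph{Nuclear Phys. B} 622, 2002.

\bibitem[Kos25]{Kos25} I.~Kostov. Sine-Liouville gravity as a vertex model on
planar graphs. arXiv:2512.18916, 2025.

\bibitem[LRV15]{LRV15} H.~Lacoin, R.~Rhodes and V.~Vargas. Complex Gaussian
multiplicative chaos. \emph{Comm. Math. Phys.} 337, 2015.

\bibitem[LRV22]{LRV22} H.~Lacoin, R.~Rhodes and V.~Vargas. Path integral for
quantum Mabuchi K-energy. \emph{Duke Math. J.} 171, 2022.

\bibitem[LRV23]{LRV23} H.~Lacoin, R.~Rhodes and V.~Vargas. A probabilistic
approach of ultraviolet renormalization in the boundary Sine-Gordon model.
\emph{Probab. Theory Related Fields} 185, 2023.

\bibitem[Mey26]{Mey26} S.-J.~Meyer. An FBSDE construction of the sine-Gordon
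EQFT for $\beta^2<\frac67\,8\pi$ and perturbative renormalization in the full
subcritical regime. arXiv:2607.20632, 2026.

\bibitem[Moo92]{Moo92} G.~Moore. Gravitational phase transitions and the
Sine-Gordon model. arXiv:hep-th/9203061, 1992.

\bibitem[NRS86]{NRS86} F.~Nicol\`o, J.~Renn and A.~Steinmann. On the massive
sine-Gordon equation in all regions of collapse. \emph{Comm. Math. Phys.} 105,
1986.

\bibitem[Pol84]{Pol84} J.~Polchinski. Renormalization and effective
Lagrangians. \emph{Nuclear Phys. B} 231, 1984.

\bibitem[Pol88]{Pol88} J.~Polchinski. Scale and conformal invariance in quantum
field theory. \emph{Nuclear Phys. B} 303, 1988.

\end{thebibliography}

\end{document}
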